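\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\bm{x}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\viol}{\mathrm{viol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\Walk}{\textsc{Walk}}
\newcommand{\Improve}{\textsc{Improve}}
\newcommand{\Grow}{\textsc{Grow}}
\newcommand{\Update}{\textsc{Update}}
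\newcounter{alg}
\newcommand{\algbox}[2]{\begin{center}\fbox{\parbox{0.93\textwidth}{%
\refstepcounter{alg}\textbf{Algorithm \thealg:} #1 #2}}\end{center}}

\title{DNF Learning via Locally Stationary Random Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give three results on distribution-free learning of $s$-term DNF formulas over $\zo^n$ with membership queries. Each improves a theorem of Alman, Nadimpalli, Patel and Servedio.
\begin{itemize}
\item[(1)] Starting from any satisfying assignment, $O(n^2)$ queries find a term of the formula up to $O(\log s)$ missing literals. This gives a list-decoding algorithm whose list size is optimal up to a factor $O(s\log s)$.
\item[(2)] DNFs whose terms all have the same size can be learned in time $\poly(n)\cdot s^{O(\log s)}$ with DNF hypotheses, in both the PAC model and the exact learning model. The previous bound was $\exp(\log^{O(1)}(ns))$, in the PAC model only. If secure signature schemes exist, the exponent cannot be lowered to $o(\log s)$ without beating exhaustive search for juntas by more than a constant factor in the exponent.
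\item[(3)] \emph{Every} $s$-term DNF can be learned exactly in time $\poly(n)\cdot 2^{\tilde O(s^{1/3})}$. The previous bound was $\poly(n)\cdot 2^{\tilde O(\sqrt s)}$.
\end{itemize}
All three rest on the fact that a random walk on any subset of the hypercube soon stops gaining entropy, whether or not it mixes.
\end{abstract}

\section{Introduction}

\subsection{Background}

The complexity of learning an OR of $s$ conjunctions over $\zo^n$ has been open since Valiant introduced the PAC model \cite{Val84}. In that model the learner sees examples $(\bx,f(\bx))$, with $\bx$ drawn from an unknown and arbitrary distribution, and must output a hypothesis with error at most $\eps$. We also allow \emph{membership queries}, which return $f(x)$ for any chosen $x$, and call the result the PAC+MQ model. In Angluin's \emph{exact learning} model \cite{Ang88}, the random examples are replaced by \emph{equivalence queries}: the learner proposes a hypothesis and, unless it equals $f$, receives an adversarially chosen counterexample. An exact learner yields a PAC+MQ learner with polynomial overhead.

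\medskip\noindent{\bf Arbitrary DNFs.}
The best running time known as a function of $n$ is $2^{O(n^{1/3}\log n\log s)}$, due to Klivans and Servedio \cite{KS04}, who built on work of Bshouty \cite{Bsh96}. Their algorithm makes no membership queries. With queries, Blum and Rudich \cite{BR95} achieved time $\poly(n)\cdot 2^{O(s)}$. This stood for over thirty years, until Alman, Nadimpalli, Patel and Servedio \cite{ANPS25b} obtained $\poly(n)\cdot2^{\tilde O(\sqrt s)}$. Angluin and Kharitonov \cite{AK95} showed that there is a limit to what queries can do: under cryptographic assumptions, a polynomial-time DNF learner that uses membership queries gives one that does not.

\medskip\noindent{\bf List-decoding and exact DNFs.}
Our starting point is an earlier paper of Alman, Nadimpalli, Patel and Servedio \cite{ANPS25a}, which has two main theorems. The first produces, in time $(ns)^{O(\log(ns))}$ once a positive example has been drawn, a list of terms that contains some term of $f$. The second concerns \emph{exact DNFs}, whose terms all have the same size, and learns them in the PAC+MQ model in time $\exp(\log^{O(1)}(ns))\cdot\poly(1/\eps)$. Both are derived from a quasi-polynomial bound on the ``local mixing time'' of a graph that is covered by a few expanders. The authors state that they expect the second theorem to extend to exact learning. We know of no later improvement to any of these results.

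\subsection{Our Results}

Our algorithms are randomized and succeed with probability at least $0.99$ unless we say otherwise. Logarithms are base two, and $s\ge2$. Our first result shows that nearly all of a term can be found in polynomial time.

\begin{theorem}[List-decoding a term]\label{thm:list}
Let $f=T_1\vee\dots\vee T_s$ be any DNF over $\zo^n$.
\begin{itemize}
\item[(i)] Given $y\in f^{-1}(1)$, one can use $O(n^2)$ membership queries and $\poly(n)$ time to find a term which, with probability at least $1/2$, is some $T_i$ with at most $2\log s+2$ literals deleted.
\item[(ii)] Let $p$ be the probability that a random example is positive. There is a PAC+MQ algorithm that draws $O(1/p)$ examples, uses $\poly(n,s)\binom{n}{\le\log s}$ further time, and outputs a list of $O(s\log s)\binom{n}{\le \log s}$ terms that contains some $T_i$.
\item[(iii)] Any algorithm whose list contains some $T_i$ with probability $0.99$, for every such formula, has expected list size at least $0.99\binom{n}{\lfloor\log s\rfloor}$ on some formula.
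\end{itemize}
\end{theorem}

Our second result concerns exact DNFs. Define the \emph{spread} of a DNF to be $\max_i|T_i|-\min_i|T_i|$, so that exact DNFs are those of spread zero.

\begin{theorem}[Learning exact DNFs]\label{thm:exact}
The class of $s$-term exact DNFs can be learned
\begin{itemize}
\item[(i)] in the PAC+MQ model in time $\poly(n,1/\eps)\cdot s^{O(\log s)}$, with a DNF hypothesis that has $O(s\log(1/\eps))$ terms; and
\item[(ii)] in the exact learning model in time $\poly(n)\cdot s^{O(\log s)}$, with DNF hypotheses.
\end{itemize}
For DNFs of spread $\Delta$, both statements hold with $(s+\Delta)^{O(\Delta+\log s)}$ in place of $s^{O(\log s)}$. If the hypotheses need not be DNFs, exact learning takes time $\poly(n)\cdot(s+\Delta)^{O(\sqrt{\Delta+1}\,\log s)}$.
\end{theorem}

In particular, exact DNFs with $2^{O(\sqrt{\log n})}$ terms are learnable in polynomial time. The next theorem, an adaptation of \cite{AK95}, indicates that $\log s$ is the correct exponent.

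\begin{theorem}[Conditional optimality]\label{thm:hard}
Assume that there is a signature scheme secure against circuits of size $N^{O(\log N)}$, where $N$ is the security parameter. Suppose that $s$-term exact DNFs can be learned to error $1/10$ in the PAC+MQ model, with arbitrary hypotheses, in time $t(n+s)$, where $t$ is nondecreasing and $t(N)\le N^{O(\log N)}$. Then $\lfloor\log N\rfloor$-juntas over $N$ variables can be learned to error $1/10$ with probability $0.98$, from random examples alone, in time $(N\cdot t(N^{O(1)}))^{O(1)}$.
\end{theorem}

So a running time of $\poly(n)\cdot s^{o(\log s)}$ would give an $N^{o(\log N)}$-time junta learner, and none is known. Vardi \cite{Var26} recently proved that such juntas cannot be learned in polynomial time if, for some $\beta\in(1/2,1)$, Learning with Errors in dimension $m$ has no $2^{O(m^\beta)}$-time distinguisher. If it has no $2^{o(m)}$-time distinguisher, he rules out time $N^{o(\log N/(\log\log N)^2)}$.

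Our last result makes no assumption about the sizes of the terms.

\begin{theorem}[Learning arbitrary DNFs]\label{thm:general}
The class of all $s$-term DNFs can be learned in the exact learning model, and hence in the PAC+MQ model, in time $\poly(n)\cdot 2^{O(s^{1/3}\log^{7/3}s)}$ (times $\poly(1/\eps)$ in the PAC+MQ model).
\end{theorem}

This improves the exponent $1/2$ of \cite{ANPS25b} to $1/3$. Up to logarithmic factors, it is the Klivans--Servedio bound with the number of variables replaced by the number of terms. It gives polynomial time for $s$ up to $(\log n)^3/(\log\log n)^7$.

\begin{remark}[What remains open]
One would most like to learn all DNFs in quasi-polynomial time, and we do not achieve this. If signatures with subexponential security exist, such an algorithm would also learn DNFs in quasi-polynomial time \emph{without} queries. Remark~\ref{rem:barriers} describes similar obstacles to improving the dependence on $\Delta$ in Theorem~\ref{thm:exact} and the exponent $1/3$ in Theorem~\ref{thm:general}.
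\end{remark}

\subsection{Technical Overview}

\subsubsection{Local Stationarity and List-Decoding}

As in \cite{ANPS25a}, we run a random walk on the satisfying assignments of $f$, but we do not ask it to mix. Its entropy never decreases and never exceeds $n$, so at a typical time it gains almost nothing from another step. This forces adjacent points to have nearly equal probabilities on average. The observation is due to Liu, Mohanty, Raghavendra, Rajaraman and Wu \cite{LMRRW24}, who call such distributions \emph{locally stationary}.

In a locally stationary distribution on the hypercube, the expected number of coordinates that can be flipped is at most about the entropy. A distribution on a union of $s$ subcubes has entropy at most $\log s$ plus the expected dimension of the subcube. So at a typical point $x$ of the walk, flipping a literal of a satisfied term makes $f$ false, for all but about $\log s$ of those literals. Querying the $n$ neighbors of $x$ then gives Theorem~\ref{thm:list}.

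\subsubsection{Learning Exact DNFs}

Suppose that $y$ satisfies an unknown term $T^\star$, and that we know a term $C$ that differs from $T^\star$ in $d$ literals. Choose each variable with probability about $(\log s)/d$. Fixing the chosen variables at random, subject to not falsifying $T^\star$, kills every term that is far from $T^\star$ on the scale $d$. We cannot sample this restriction directly, but $C$ misdescribes only $O(\log s)$ of the chosen variables. Because no term is much shorter than $T^\star$, a breadth-first search produces $\poly(s)$ restrictions that include the desired one. Applying Theorem~\ref{thm:list} to the restricted formula then halves $d$.

This takes the place of the search for ``far points'' in \cite{ANPS25a}, which also uses noise to escape from unwanted terms. In \emph{polynomial} time it locates every term satisfied by $y$ to within $O(\log s)$ literals. The factor $s^{O(\log s)}$ is spent only on those last literals.

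\subsubsection{Learning Arbitrary DNFs}

Following \cite{BR95,ANPS25b}, we look for \emph{stems}, meaning sub-terms of the terms of $f$. In \cite{ANPS25b} each stem misses $O(s)$ literals. Different stems may miss different variables, up to order $s^2$ in all, and this leads to polynomial threshold degree $\tilde O(\sqrt s)$. We find stems whose missing variables overlap heavily.

The reason this is possible is that a literal can stay hidden only if some other term is nearby to mask it. If the masking term has many variables that the walk can flip, the walk drifts away from it. Hence the masking terms that remain have few variables of their own, and each hidden variable can be charged to one of them. We formalize the charging with a closure operator that adds only $O(s\log s)$ variables to any set, and we show that each stem misses only variables of its closure. The decision tree method of \cite{Bsh96,KS04} then applies as if there were $\tilde O(s)$ variables in all.

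\part{Locally Stationary Random Walks}

\section{Preliminaries on the Hypercube and Entropy}

A \emph{term} is a set of literals on distinct variables, identified with their conjunction. We write $\var(T)\subseteq[n]$ for the variables in a set $T$ of literals, and $T|_V$ for the literals of $T$ on the variables in $V$. For $x\in\zo^n$, let $\viol(x,T)$ be the set of variables on which $x$ violates a literal of $T$, and let $\dist(x,T)=|\viol(x,T)|$. The point $x^{\oplus Q}$ is $x$ with the coordinates in $Q$ flipped. The point $(x_V,w)$ agrees with $x$ on $V$ and with $w$ elsewhere. An \emph{edge} of $\Omega\subseteq\zo^n$ is a pair of points of $\Omega$ at Hamming distance one.

Let $\Ent$ denote Shannon entropy and $\Ent_2$ the binary entropy function. For $a,b\ge0$ put
\[
\varphi(a,b)=(a+b)\Big(1-\Ent_2\Big(\frac a{a+b}\Big)\Big),\qquad \varphi(0,0)=0 .
\]
If two probabilities $a,b$ in a distribution are replaced by their average, the entropy rises by exactly $\varphi(a,b)$. The function $\varphi$ is convex, being the perspective of $1-\Ent_2$. The standard inequality $\Ent_2(p)\le2\sqrt{p(1-p)}$ gives
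\begin{equation}\label{eq:hellinger}
\varphi(a,b)\ge(\sqrt a-\sqrt b)^2 .
\end{equation}

\section{Local Stationarity}

\algbox{\Walk$(\Omega,y,\tau)$, for $y\in\Omega\subseteq\zo^n$.}{
\begin{enumerate}
\item Set $x\gets y$ and draw $t$ uniformly from $\{0,\dots,\tau-1\}$.
\item Repeat $t$ times: draw $v\in[n]$ uniformly, and if $x^{\oplus v}\in\Omega$ then set $x\gets x^{\oplus v}$ with probability $1/2$.
\item Return $x$.
\end{enumerate}}

In this section $\bx$ is the output of \Walk$(\Omega,y,\tau)$ and $\nu$ is its law. The first lemma is a discrete-time form of the local stationarity theorem of \cite{LMRRW24}.

\begin{lemma}\label{lem:stationary}
Let $G(\nu)=\sum\varphi(\nu(x),\nu(x'))$, summed over the edges $\{x,x'\}$ of $\Omega$. Then $G(\nu)\le n^2/\tau$.
\end{lemma}

\begin{proof}
Let $\nu_t$ be the law after $t$ steps, and let $\nu_t^v$ be obtained by averaging $\nu_t$ across every edge of $\Omega$ in direction $v$. Then $\nu_{t+1}=\frac1n\sum_v\nu_t^v$. By concavity of entropy,
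\[
\Ent(\nu_{t+1})-\Ent(\nu_t)\ge\frac1n\sum_v\big(\Ent(\nu^v_t)-\Ent(\nu_t)\big)=\frac{G(\nu_t)}n .
\]
Hence $\sum_{t<\tau}G(\nu_t)\le n\Ent(\nu_\tau)\le n^2$. Finally, $G$ is convex and $\nu$ is the average of $\nu_0,\dots,\nu_{\tau-1}$.
\end{proof}

\subsection{Degree Is Bounded by Entropy}

Let $\deg_\Omega(x)$ be the number of edges of $\Omega$ at $x$. The next argument follows the familiar entropy proof of the edge-isoperimetric inequality.

\begin{lemma}\label{lem:degree}
$\E[\deg_\Omega(\bx)]\le\Ent(\bx)+n^2/\tau$.
\end{lemma}

\begin{proof}
The left side is the sum of $a+b$ over all edges, where $a$ and $b$ are the probabilities of the two endpoints. Write $a+b=\varphi(a,b)+(a+b)\Ent_2(a/(a+b))$. Summing the last term over the edges in direction $v$ gives $\Ent(\bx_v\mid\bx_{[n]\setminus v})$. By the chain rule these conditional entropies sum to at most $\Ent(\bx)$. Now apply Lemma~\ref{lem:stationary}.
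\end{proof}

\subsection{The Walk Leaves Any Subcube That It Can Leave}

\begin{definition}[Loose points]
Fix an integer $q\ge1$ and a term $M$. A point $x\in\Omega$ is \emph{$M$-loose} if $\dist(x,M)\le2q$ and there is a set $L\subseteq\var(M)\setminus\viol(x,M)$ of size $6q$ such that $x^{\oplus Q}\in\Omega$ for every $Q\subseteq L$ with $|Q|\le q$.
\end{definition}

\begin{lemma}\label{lem:loose}
If $\tau\ge2^{5q}n^2$, then $\Pr[\bx\text{ is $M$-loose}]\le3\cdot2^{-q}$ for every term $M$.
\end{lemma}

\begin{proof}
Fix a set $L_x$ for each loose point $x$. For each $Q\subseteq L_x$ of size $q$, flipping the coordinates of $Q$ in increasing order gives a path in $\Omega$ from $x$ to $x^{\oplus Q}$. For an edge $e=\{u,u'\}$ put $\delta_e=(\sqrt{\nu(u)}-\sqrt{\nu(u')})^2$. The triangle inequality and Cauchy--Schwarz give
\[
\nu(x)\le2\nu(x^{\oplus Q})+2q\sum_{e\text{ on the path}}\delta_e .
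\]
We sum this over all pairs $(x,Q)$. Every point $u$ of the path has $\dist(u,M)\le3q$, and $x$ is recovered from $u$ by flipping a subset of $\viol(u,M)$. So a given point equals $x^{\oplus Q}$ for at most $\binom{3q}{q}$ pairs, and a given edge is used by at most $2^{3q}\binom{6q}q$ pairs. Also $\sum_e\delta_e\le2^{-5q}$, by \eqref{eq:hellinger} and Lemma~\ref{lem:stationary}. Dividing by $\binom{6q}{q}$, we get
\[
\Pr[\bx\text{ is $M$-loose}]\le2\binom{3q}q\Big/\binom{6q}q+2q\cdot2^{-2q}\le3\cdot2^{-q}.\qedhere
\]
\end{proof}

\subsection{Local Mixing in Polynomial Time}

We will not need local mixing, but the same reasoning gives a polynomial bound for it. Closely related statements appear in \cite{CWZZ23,LMRRW24}.

\begin{proposition}\label{prop:mixing}
Let $\Gamma=(V,E)$ be a loopless graph with all degrees between $1$ and $d$, and let $V=A_1\cup\dots\cup A_s$. Suppose that every $U\subseteq A_i$ with $|U|\le|A_i|/2$ has at least $\theta|U|$ edges to $A_i\setminus U$. For any starting vertex and any $\eps>0$, there are a time $t\le2sd^2\log(d|V|)/(\theta\eps)^2$, an index $i$, and an event of probability at least $1/(sd)$, conditioned on which the lazy walk at time $t$ is $\eps$-close in total variation to uniform on $A_i$. The event may use independent randomness.
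\end{proposition}

\begin{proof}
Let $\nu_t$ be the law at time $t$ and let $g_t(x)=\nu_t(x)/\deg(x)$. Giving mass $g_t(x)$ to each half-edge at $x$ defines a distribution of entropy at most $\log(d|V|)$. A lazy step averages this distribution across each edge and then around each vertex. By \eqref{eq:hellinger}, the entropy rises by at least $\mathcal E_t=\sum_{xx'\in E}(\sqrt{g_t(x)}-\sqrt{g_t(x')})^2$. So some $t$ in the stated range has $\mathcal E_t\le(\theta\eps)^2/(2sd^2)$.

Choose $i$ with $\nu_t(A_i)\ge1/s$. Consider the event that the walk is at some $x\in A_i$ and a coin of bias $1/\deg(x)$ lands heads. It has probability $Z=\sum_{x\in A_i}g_t(x)\ge1/(sd)$, and the conditional law is $g_t/Z$. Let $\psi=\sqrt{g_t/Z}$ on $A_i$, and let $u$ be the positive constant unit vector on $A_i$. The Laplacian of $\Gamma[A_i]$ has spectral gap at least $\theta^2/(2d)$ by Cheeger's inequality \cite{Moh89}. Hence $1-\langle\psi,u\rangle^2\le2d\mathcal E_t/(\theta^2Z)\le\eps^2$. The total variation distance is at most $\sqrt{1-\langle\psi,u\rangle^2}$.
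\end{proof}

The corresponding time and inverse probability in \cite{ANPS25a} are $(sd\log|V|\log(1/\eps)/\theta)^{O(\log s)}$. Our dependence on $\eps$ is weaker, but their applications take $\eps=1/n$.

\part{Applications to Learning DNF}

\section{Preliminaries}

We fix a representation $f=T_1\vee\dots\vee T_s$ and call the $T_i$ \emph{true terms}. Repetition is allowed, so $s$ is only an upper bound. We assume that the learner knows $s$, and in Section~\ref{sec:exact} also the range of term sizes. Otherwise it tries all values in parallel at polynomial cost. We have not optimized any constants.

A point is \emph{positive} or \emph{negative} according to the value of $f$. The \emph{stem} $\sigma_f(x)$ of a positive point $x$ consists of the literals that $x$ satisfies on the variables $v$ with $f(x^{\oplus v})=0$. It can be computed with $n$ queries, and it is contained in every true term that $x$ satisfies. We measure the distance between terms by the metric
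\begin{equation}\label{eq:rho}
\rho(T,T')=|T\triangle T'|=2|T\setminus T'|+|T'|-|T| .
\end{equation}
We use two published results.

\begin{fact}[\cite{KS04}]\label{fact:ks}
A DNF with at most $S\ge2$ terms, each of size at most $t$, is the sign of a real polynomial of degree $O(\sqrt t\log S)$ that does not vanish on Boolean inputs.
\end{fact}

\begin{fact}[\cite{MT94}]\label{fact:mt}
There is an algorithm for learning halfspaces over $\zo^N$ from equivalence queries which, as long as its counterexamples are consistent with some halfspace, receives at most $\poly(N)$ of them and runs in $\poly(N)$ time.
\end{fact}

\section{List-Decoding a Term: Proof of Theorem~\ref{thm:list}}

Let $\bx$ be the output of \Walk$(f^{-1}(1),y,\tau)$, and let $\bm T$ be the first true term that it satisfies. Given $\bm T$, the point $\bx$ takes at most $2^{n-|\bm T|}$ values. Thus $\Ent(\bx)\le\log s+\E[n-|\bm T|]$. The degree of $\bx$ in $f^{-1}(1)$ is $n-|\sigma_f(\bx)|$, so Lemma~\ref{lem:degree} gives
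\begin{equation}\label{eq:missing}
\E\big[\,|\bm T\setminus\sigma_f(\bx)|\,\big]\le\log s+n^2/\tau .
\end{equation}
Part (i) follows from Markov's inequality with $\tau=n^2$.

For (ii), draw examples until one is positive, and take $\tau=2sn^2$. Since $\lfloor\log s\rfloor+1\ge\log(s+1)\ge\log s+1/s$, Markov's inequality and \eqref{eq:missing} show that $|\bm T\setminus\sigma_f(\bx)|\le\lfloor\log s\rfloor$ with probability at least $1/(2s(\log s+1))$. Repeat the walk $O(s\log s)$ times. Each time, list all terms formed by adding to $\sigma_f(\bx)$ at most $\log s$ literals satisfied by $\bx$.

For (iii), let $J$ be any set of $\lfloor\log s\rfloor$ variables. The constant function $1$ is the OR of the $2^{|J|}\le s$ terms with variable set $J$. The algorithm's behavior does not depend on $J$. So for every $J$, its list contains a term with variable set $J$ with probability at least $0.99$. \qed

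\section{Learning Exact DNFs}\label{sec:exact}

Throughout this section every true term has size between $k$ and $k+\Delta$. Set
\[
\ell=\lceil\log(100s)\rceil,\qquad\lambda=300\ell,\qquad r_0=\Delta+4\lambda,\qquad r=4r_0=O(\Delta+\log s).
\]

\begin{definition}[Lists of centers]
A \emph{list of centers} is a set $\calC$ of terms, each of size at most $k+r_0$ and within distance $r_0$ of a true term, whose pairwise distances exceed $2r_0$.
\end{definition}

Two centers cannot be within $r_0$ of the same true term, so $|\calC|\le s$. The main step is the following proposition, which we prove in Section~\ref{sec:centers}.

\begin{proposition}\label{prop:centers}
Given a list of centers, a positive point $y$ and $\delta>0$, one can do the following in time $\poly(n,s,\log(1/\delta))$, with probability $1-\delta$: extend the list to a list of centers such that \emph{every} true term satisfied by $y$ is within distance $r$ of a center.
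\end{proposition}

Enumerating the terms near the centers already gives running time $n^{O(r)}$. We first explain how to remove $n$ from the base.

\subsection{Finding the Variables That Matter}

With each center $C$ we keep a set $R_C$ of variables, initially empty. A \emph{candidate} is a term that, for some center $C$, is within distance $r$ of $C$ and coincides with $C$ outside $R_C$. We grow $R_C$ by using noise of rate about $1/s$ to silence distant terms, an idea from \cite{ANPS25b}.

\begin{lemma}\label{lem:candidates}
Suppose that at most $m$ labeled points arrive one at a time, chosen adaptively. In total time $\poly(n,s,m)$ one can maintain a list of centers and sets $R_C$, all of which only grow, so that with probability $0.997$ the following hold after every arrival.
\begin{itemize}
\item[(i)] Each $R_C$ has size $O(s(s+r)\log(ms))$.
\item[(ii)] There are at most $s$ candidates whose OR is consistent with all points received so far.
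\end{itemize}
\end{lemma}

\begin{proof}
Let $Z$ be the set of points received. When a positive point arrives, apply Proposition~\ref{prop:centers} with $\delta=1/(1000m)$. Put $\gamma=\lceil\log(1000m^2s^2)\rceil$ and $\Lambda=8(s+r)\gamma$. After each arrival, draw $\gamma$ fresh restrictions $\pi$ for each center $C$. Each restriction fixes each variable outside $\var(C)$ independently with probability $1/(2(s+r))$, to a uniform value. Write $x^\pi$ for $x$ overwritten by $\pi$. Apply the following rules, over all $y,z\in Z$ and all these $\pi$, until neither changes $R_C$.
\begin{itemize}
\item[(R1)] If $\dist(y,C)\le r$ and $f(y^\pi)=1$, add $\viol(y,C)$ to $R_C$.
\item[(R2)] Let $u=(z_{R_C\cup\var(C)},y)$. If $\dist(z,C)\le r$, $f(z^\pi)=0$ and $f(u^\pi)=1$, follow a shortest path from $z^\pi$ to $u^\pi$, and add to $R_C$ the first variable whose flip makes $f$ true.
\end{itemize}
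We claim that each of the following holds for all arrivals and all centers, except with probability $1/1000$.
\begin{itemize}
\item[(a)] Each $\pi$ falsifies every true term that has more than $\Lambda$ variables outside $\var(C)$.
\item[(b)] For every true term $T$ with $\rho(T,C)\le r$ and every $z\in Z$, some $\pi$ fixes no variable of $T$ and, if $z$ is negative, has $f(z^\pi)=0$.
\end{itemize}
For (a), a given term survives a given $\pi$ with probability at most $e^{-2\gamma}$. For (b), it suffices that $\pi$ avoid the at most $r$ variables of $T$ outside $\var(C)$ and, if $z$ is negative, one violated variable from each true term. This has probability at least $1/2$. Union bounds give the claim.

To prove (i), consider a positive point that agrees with $\pi$ and violates at most $r$ literals of $C$. By (a), any true term $T$ that it satisfies has $|T\setminus C|\le\Lambda+r$, and so $\rho(T,C)\le2\Lambda+3r$ by \eqref{eq:rho}. Rule (R1) adds variables of $C\setminus T$ for such a $T$, and (R2) adds a variable of $T\setminus C$. Hence $|R_C|\le s(2\Lambda+3r)$.

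To prove (ii), let $T$ be a true term satisfied by some point of $Z$, and choose a center $C$ with $\rho(T,C)\le r$. The term $T'=T|_{R_C}\cup C|_{[n]\setminus R_C}$ is a candidate. If $y\in Z$ satisfies $T$, then (b) and (R1) give $\viol(y,C)\subseteq R_C$, so $y$ satisfies $T'$. Now suppose that a negative $z\in Z$ satisfies $T'$, so that $\dist(z,C)\le r$. Form $u$ from $z$ and a point $y\in Z$ that satisfies $T$. On $R_C$, the point $u$ equals $z$ and satisfies $T$. Outside $R_C$ it equals $y$, because $y$ and $z$ both satisfy $C$ there. So $u$ satisfies $T$. By (b), rule (R2) still applies, and it adds a variable outside $R_C$. This is a contradiction, so the terms $T'$ prove (ii).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:exact}}

By Lemma~\ref{lem:candidates}(i), the number of candidates is at most $F(m)=((s+r)\log m)^{O(r)}$. Call a candidate \emph{alive} if no received negative point satisfies it.

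\paragraph{PAC learning.}
We use the greedy method of \cite{Hau88}. Let $s'=\lceil s\ln(2/\eps)\rceil$, and feed $m=O(ns'/\eps)$ random examples to Lemma~\ref{lem:candidates}. At most $s$ alive candidates cover all the positive examples. So $s'$ rounds of greedy set cover with alive candidates give a DNF that errs on at most an $\eps/2$ fraction of the sample. There are $2^{O(ns')}$ DNFs with at most $s'$ terms. By a Chernoff bound and a union bound, the true error is at most $\eps$ with probability $0.999$. Since $(\ln m)^r\le r!\,m$, the running time is $\poly(n,1/\eps)\cdot(s+r)^{O(r)}$.

\paragraph{Exact learning.}
Always propose the OR of the alive candidates, and feed each counterexample to Lemma~\ref{lem:candidates}. The set of candidates only grows. A negative counterexample kills a candidate. A positive counterexample is covered by an alive candidate once it has been processed, so it creates a new candidate. Hence there are at most $2F(m)$ counterexamples. This is less than $m$ if we take $m=(s+r)^{Ar}$ for a large constant $A$, and the running time is $\poly(n)\cdot(s+r)^{O(r)}$.

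\paragraph{Unrestricted hypotheses.}
For $\Delta\le\log s$ the last claim of the theorem follows from the bound just proved, so assume $r=O(\Delta)$. For each center $C$, take as features the variables of $R_C$, the term $C|_{[n]\setminus R_C}$, and each block of consecutive literals of $C|_{R_C}$. Deleting $r$ literals from $C|_{R_C}$ leaves at most $r+1$ blocks. So each candidate is a conjunction of at most $2r+2$ features and negated features. By Lemma~\ref{lem:candidates}(ii) and Fact~\ref{fact:ks}, the received points are consistent with a polynomial threshold function of degree $O(\sqrt r\log s)$ in the features.

Run the algorithm of Fact~\ref{fact:mt} on the monomials of that degree. Feed every counterexample to Lemma~\ref{lem:candidates}, and restart the halfspace learner whenever the features change. The number of features and the number of restarts are both $\poly(s+r,\log m)$. So there are $((s+r)\log m)^{O(\sqrt r\log s)}$ counterexamples, which is less than $m=(s+r)^{A\sqrt r\log s}$ for a large constant $A$. \qed

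\subsection{Finding Centers: Proof of Proposition~\ref{prop:centers}}\label{sec:centers}

The following procedure turns a rough description of a term into a better one.

\algbox{\Improve$(y,C,d)$, for a term $C$ satisfied by $y$, and $d\ge8r_0$.}{
\begin{enumerate}
\item Put each variable in $S$ independently with probability $p=32\ell/d$, and draw $w\in\zo^n$ uniformly. Let $z$ agree with $w$ on $S\setminus\var(C)$ and with $y$ elsewhere.
\item Let $Q$ be the subcube through $z$ with free coordinates $S\cap\var(C)$. By breadth-first search, find the connected component of $z$ among the positive points of $Q$. Fail if $z$ is negative or the component has more than $s2^\lambda$ points. Otherwise choose $z'$ uniformly from the component.
\item Let $f'$ be $f$ with the variables in $S$ fixed as in $z'$. Run the algorithm of Theorem~\ref{thm:list}(i) on $f'$ from $z'$, and let $x$ be the endpoint of its walk.
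\item Return $C'$, consisting of $\sigma_{f'}(x)$ and the literals that $z'$ satisfies on $S\cap\var(C)$.
\end{enumerate}}

\begin{lemma}\label{lem:improve}
\Improve{} runs in time $\poly(n,s)$. Suppose that $y$ satisfies a true term $T^\star$ with $\rho(C,T^\star)\le d$. Then with probability $1/\poly(s)$ there is a true term $M$, consistent with $C'$, such that $\rho(C',M)\le\lambda$ and $\rho(M,T^\star)\le d/8+\Delta$.
\end{lemma}

\begin{proof}
The running time is clear, since $2^\lambda=\poly(s)$. Note that $y$ satisfies all the literals in $C\cup T^\star$, and that $p\le1/2$. Let $z^\star$ agree with $w$ on $S\setminus\var(T^\star)$ and with $y$ elsewhere. Let $Q^\star$ be the subcube through $z^\star$ with free coordinates $S\cap\var(C)$.

Let $\calN$ be the set of true terms $M$ with $|M\setminus(C\cup T^\star)|\le d/16$. It contains $T^\star$. For $M\in\calN$ we have $|M\setminus C|\le17d/16$ and $|C|-|M|\le d+\Delta\le9d/8$, so $\rho(M,C)\le4d$ by \eqref{eq:rho}. Consider three events.
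\begin{itemize}
\item[(a)] Every $M\in\calN$ has $|S\cap\var(M\triangle C)|\le256\ell$.
\item[(b)] For every true term $M$ with $|M\setminus T^\star|>d/16$, the point $z^\star$ violates $M|_S$.
\item[(c)] No point of $Q^\star$ satisfies a true term outside $\calN$.
\end{itemize}
We show that each fails with probability at most $se^{-\ell}\le1/100$. For (a) this is a Chernoff bound, as the mean is at most $128\ell$. For (b), each literal of $M\setminus T^\star$ independently has probability at least $p/2$ of lying on a variable of $S$ and being violated by $z^\star$, and $(1-p/2)^{d/16}\le e^{-\ell}$. For (c), it likewise suffices that each literal of $M\setminus(C\cup T^\star)$ be violated throughout $Q^\star$ with probability at least $p/2$. There are three cases. If its variable is in $\var(C)$, then $y$ violates the literal, and it is enough that the variable miss $S$. If its variable is in $\var(T^\star)\setminus\var(C)$, the literal is always violated. Otherwise, with probability $p/2$ the variable is in $S$ and $w$ violates the literal.

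These events do not depend on the values of $w$ on $\var(T^\star)$. Given that they hold, $w$ agrees with $y$ on $S\cap\var(T^\star\setminus C)$ with probability at least $2^{-256\ell}$, by (a). Suppose that it does. Then $Q=Q^\star$, and both $z$ and $z^\star$ satisfy $T^\star$. The points of $Q$ that satisfy $T^\star$ form a subcube, so $z$ and $z^\star$ lie in the same component. By (a) and (c), $Q$ has at most $s2^{256\ell}$ positive points. Hence $z'=z^\star$ with probability at least $1/(s2^\lambda)$.

Given this, with probability at least $1/2$ the point $x$, extended by $z^\star$ on $S$, satisfies a true term $M$ such that $\sigma_{f'}(x)$ is $M|_{[n]\setminus S}$ with at most $2\ell$ literals deleted. By (b), $|M\setminus T^\star|\le d/16$. So $M\in\calN$, and $\rho(M,T^\star)\le d/8+\Delta$ by \eqref{eq:rho}. The extended point satisfies both $M$ and $C'$, so these terms are consistent, and on $S$ they differ only within $\var(M\triangle C)$. By (a), $\rho(C',M)\le258\ell\le\lambda$.
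\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:centers}]
We test a term $C'$ by sampling points that satisfy it. The test rejects if $|C'|>k+\Delta+\lambda$. Otherwise it accepts if $f$ has density at least $2^{-\lambda}$ on $C'$, and rejects if the density is below $2^{-\lambda-1}$. With $\poly(s)\log(n/\delta)$ samples per test, all tests below are correct with probability $1-\delta/2$.

A term $C'$ as in Lemma~\ref{lem:improve} is accepted. Conversely, if $C'$ is accepted then some true term $T$ has density at least $2^{-\lambda-1}/s$ on $C'$. Thus $|T\setminus C'|\le\lambda+\ell$, and \eqref{eq:rho} gives $\rho(T,C')\le3\lambda+2\ell+\Delta\le r_0$. So we keep a list of centers if we insert each accepted term unless it is within $2r_0$ of an existing center.

Go through the scales $d=8r_02^i$ for $i=\lceil\log n\rceil,\dots,1,0$. At each scale, consider the empty term and each center present at the start of that scale. Delete its literals that $y$ violates, run \Improve{} on the result $\poly(s)\log(n/\delta)$ times, and test and insert the outputs.

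Let $T^\star$ be a true term satisfied by $y$. It is within distance $n$ of the empty term, and the deletions do not increase any distance to $T^\star$. Suppose that one of the terms considered at scale $d$ is within $d$ of $T^\star$. By Lemma~\ref{lem:improve}, except with probability $\delta/(4sn)$, after this scale some center is within
\[
2r_0+\lambda+d/8+\Delta\le3r_0+d/8\le d/2
\]
of $T^\star$. After the last scale the distance is at most $4r_0=r$. A union bound over the scales and true terms completes the proof.
\end{proof}

\section{Learning Arbitrary DNFs}\label{sec:general}

In this section we set
\[
q=5\lceil\log s\rceil+30,\qquad c=14q,\qquad D=2cs=O(s\log s),
\]
and every walk has $\tau=2^{5q}n^2=\poly(n,s)$.

The learner keeps at most $s$ positive points $x^1,x^2,\dots$, called \emph{anchors}, together with their stems $\sigma_j=\sigma_f(x^j)$. For each $j$ it keeps a set $H_j$ of variables disjoint from $\var(\sigma_j)$, and we write $V_j=\var(\sigma_j)\cup H_j$. It also keeps a random string $w\in\zo^n$. These define
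\[
h(x)=\bigvee_j\big(\sigma_j(x)\wedge f(x_{V_j},w)\big),
\]
which the learner can evaluate with at most $s$ membership queries. Initially there are no anchors and $h\equiv0$. We will show that $h$ always has a low-degree representation, and that it needs to be corrected only $\poly(s)$ times.

\subsection{The Closure of a Set of Variables}

The notions in this subsection are used only in the analysis. They resemble the closures of expander graphs used in proof complexity \cite{ABRW04}.

The \emph{owners} are the true terms and the current stems, counted with multiplicity, so there are at most $2s$ of them. A term is \emph{inside} $K\subseteq[n]$ if all its variables lie in $K$. Let $\omega(K)$ be the number of owners inside $K$, and let $\Phi(K)=|K|-c\,\omega(K)$. Call $K$ \emph{closed} if $\Phi(K')>\Phi(K)$ for every $K'\supsetneq K$.

\begin{lemma}\label{lem:closure}
\leavevmode
\begin{itemize}
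\item[(i)] Every $V\subseteq[n]$ has a smallest closed superset $\cl(V)$, and
$|\cl(V)\setminus V|\le c\,(\omega(\cl(V))-\omega(V))\le D$.
\item[(ii)] If $K$ is closed and $\calM$ is a nonempty family of owners, none inside $K$, then more than $c|\calM|$ variables outside $K$ occur in $\calM$.
\item[(iii)] The set $\cl(V)$ can only grow when $V$ grows or an owner is added.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\omega$ is supermodular, $\Phi$ is submodular. Among the supersets of $V$ that minimize $\Phi$, let $K$ be maximal. Then $K$ is closed, and $\Phi(K)\le\Phi(V)$ is the inequality in (i). If $K'\supseteq V$ is closed, then
\[
\Phi(K\cup K')\le\Phi(K')+\Phi(K)-\Phi(K\cap K')\le\Phi(K'),
\]
so $K\subseteq K'$. This proves (i). For (ii), add the variables of $\calM$ to $K$ and use the definition. For (iii), note that a set that is closed after an owner is added was also closed before.
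\end{proof}

Let $K_j$ be the value of $\cl(\var(\sigma_j))$ just before $\sigma_j$ became an owner. This set does not change afterwards, and Lemma~\ref{lem:closure}(ii) holds for $K_j$ and any family of true terms. We maintain three invariants.
\begin{itemize}
\item[(I1)] $H_j\subseteq K_j$. In particular, $|H_j|\le D$.
\item[(I2)] Every true term not inside $K_j$ has more than $2q$ literals outside $K_j$ that $x^j$ violates.
\item[(I3)] No two anchors satisfy the same true term.
\end{itemize}

\subsection{Proof of Theorem~\ref{thm:general}}

The theorem follows from two propositions. The \emph{features} are the stems $\sigma_j$ and the variables in $\bigcup_jH_j$. By (I1) and (I3) there are at most $s+sD$ of them.

\begin{proposition}\label{prop:ptf}
If the invariants hold, then $h$ is the sign of a polynomial of degree $O(D^{1/3}\log s)$ in the features.
\end{proposition}

\begin{proposition}\label{prop:update}
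There is a $\poly(n,s)$-time procedure \Update{} that takes a point $y$ with $h(y)\ne f(y)$ and either adds an anchor or enlarges some $H_j$. Each call preserves the invariants except with probability $11s^22^{-q}$, even if $y$ depends on $w$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Run the algorithm of Fact~\ref{fact:mt} on the monomials in the features of the degree given by Proposition~\ref{prop:ptf}. There are $2^{O(s^{1/3}\log^{7/3}s)}$ such monomials. On receiving a counterexample $y$, compute $h(y)$. If $h(y)=f(y)$, pass $y$ to the halfspace learner. Otherwise call \Update$(y)$ and restart the halfspace learner.

Between restarts, all points passed to the halfspace learner are labeled by $h$, so Proposition~\ref{prop:ptf} and Fact~\ref{fact:mt} bound their number and the time spent. While the invariants hold there are at most $s+sD\le29qs^2$ updates. The total failure probability is at most $(29qs^2+1)\cdot11s^22^{-q}<0.01$.
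\end{proof}

\subsection{A Low-Degree Representation: Proof of Proposition~\ref{prop:ptf}}

When $\sigma_j(x)=1$, the value $f(x_{V_j},w)$ is given by a DNF with at most $s$ terms in the variables $H_j$. So $h$ is a DNF with at most $s^2$ terms, each consisting of one stem $\sigma_j$ and some literals on $H_j$. Let $t=\lceil D^{2/3}\rceil$. We build a decision tree that queries features, and we mark one answer at each node as \emph{rare}. Branches that no input reaches are discarded. The first phase of the construction is new. The rest follows \cite{Blu92,Bsh96,KS04}.

\paragraph{Querying stems.}
Let $I$ index the stems found true so far. Put $U_I=\bigcup_{i\in I}\var(\sigma_i)$ and $K_I=\cl(U_I)$, using the current owners. While some unqueried stem $\sigma_j$ has $|H_j\setminus K_I|>t$, query it. The answer ``true'' is rare.

By (I1) and Lemma~\ref{lem:closure}(iii), $H_j\subseteq K_{I\cup\{j\}}=\cl(K_I\cup\var(\sigma_j))$. Since $H_j$ is disjoint from $\var(\sigma_j)$, this closure adds more than $t$ variables. By Lemma~\ref{lem:closure}(i), a rare answer therefore raises $\omega(K_I)$ by more than $t/c$. So each path has at most $2sc/t=D/t$ rare answers in this phase.

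When the phase ends, delete the terms whose stems were found false, and substitute the values on $U_I$, which are now known. The set $Y=K_I\setminus U_I$ has size at most $D$. Each remaining term has at most $t+1$ features outside $Y$.

\paragraph{Querying variables.}
Call a remaining term \emph{long} if it has more than $t$ unqueried variables in $Y$. While there are long terms, some literal on an unqueried variable of $Y$ occurs in at least a $t/(2D)$ fraction of them. Query that variable, and simplify. The answer that falsifies the literal is rare, and it removes those terms. So each path has $O((D/t)\log s)$ rare answers in this phase.

\paragraph{Assembling the polynomial.}
At the $i$th leaf, $h$ is a DNF with at most $s^2$ terms of size at most $2t+1$ in the features. By Fact~\ref{fact:ks}, it is the sign of a nonvanishing polynomial $p_i$ of degree $O(\sqrt t\log s)$. Let $P_i$ be the indicator that all the rare answers on the path to leaf $i$ are correct. It has degree $O((D/t)\log s)$. Number the leaves so that the rare subtree of each node comes first. If $x$ reaches leaf $i$, then $P_i(x)=1$. Moreover $P_{i'}(x)=0$ for $i'<i$, because the path to $i'$ leaves the path to $i$ by a rare answer. Hence $h$ is the sign of $\sum_iA^{-i}P_ip_i$ for all large enough $A$. \qed

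\subsection{Correcting Errors: Proof of Proposition~\ref{prop:update}}

\algbox{\Update$(y)$, for $h(y)\neq f(y)$.}{
\begin{enumerate}
\item If $f(y)=0$, choose $j$ with $\sigma_j(y)=f(y_{V_j},w)=1$, and call \Grow$(j,y,(y_{V_j},w))$.
\item If $f(y)=1$, let $\Omega=\{x:f(x)=1,\ h(x)=0\}$ and $x\gets\Walk(\Omega,y,\tau)$.
\begin{itemize}
\item[(a)] If $\sigma_j(x)=f(x_{V_j},x^j)=1$ for some $j$, call \Grow$(j,(x_{V_j},w),(x_{V_j},x^j))$.
\item[(b)] Otherwise make $x$ a new anchor, with an empty set $H_j$.
\end{itemize}
\item Draw a new uniformly random $w$.
\end{enumerate}}

\algbox{\Grow$(j,z,u)$, for a negative $z$ and a positive $u$ that agree on $V_j$.}{
\begin{enumerate}
\item Let $\Omega'$ be the set of negative points that agree with $z$ on $V_j$, and let $z'\gets\Walk(\Omega',z,\tau)$.
\item Form $u'$ by copying each coordinate from $z'$ or from $u$, independently and uniformly.
\item Follow a shortest path from $z'$ to $u'$, and then one from $u'$ to $u$. Add to $H_j$ the first variable whose flip makes $f$ true.
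\end{enumerate}}

Call $w$ \emph{good} if the following hold for every $j$ and every true term $M$.
\begin{itemize}
\item[(W1)] If $M$ has more than $q$ literals outside $V_j$, then $w$ violates at least one of them.
\item[(W2)] If $M$ is not inside $K_j$, then $w$ violates more than $2q$ of its literals outside $K_j$.
\end{itemize}
In (W2) there are more than $14q$ such literals, by Lemma~\ref{lem:closure}(ii). The string $w$ is drawn after the sets $V_j$ and $K_j$ are determined. By Hoeffding's inequality and a union bound, it is good except with probability $2s^22^{-q}$. Say that a term $M$ is \emph{near} a point $x$ if $\dist(x,M)\le2q$.

\begin{lemma}\label{lem:grow}
Suppose that $V_j\subseteq K_j$ and that every true term near $u$ is inside $K_j$. Then \Grow$(j,z,u)$ adds a variable of $K_j\setminus V_j$, except with probability $5s2^{-q}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:loose}, except with probability $3s2^{-q}$ the point $z'$ is not $M$-loose in $\Omega'$ for any true term $M$. Let $B$ be the union of the sets $\viol(z',M)$ over the true terms $M$ near $z'$. Flipping at most $q$ variables outside $B\cup V_j$ keeps $z'$ in $\Omega'$: the terms that are not near are out of reach, and each near term keeps a violated literal. So each near term has fewer than $6q$ variables outside $B\cup V_j$.

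Let $\calM$ be the family of true terms that are near $z'$ and not inside $K_j$. Each variable of $B\setminus K_j$ is violated in a member of $\calM$. Hence at most $(2q+6q)|\calM|$ variables outside $K_j$ occur in $\calM$, and Lemma~\ref{lem:closure}(ii) shows that $\calM$ is empty.

Thus any true term $M$ that is not inside $K_j$ is near neither $z'$ nor $u$. Except with probability $2\cdot2^{-2q}$, the point $u'$ agrees with $z'$ on a variable of $\viol(z',M)$ and with $u$ on a variable of $\viol(u,M)$. In that case $M$ is false along the entire path. So the first positive point on the path satisfies a term inside $K_j$, and the variable just flipped belongs to that term. No variable of $V_j$ is ever flipped.
\end{proof}

The next lemma is the heart of the argument. It says that the walk finds a stem that misses only variables of its own closure.

\begin{lemma}\label{lem:anchor}
Suppose that $w$ is good. Let $x$ be the output of the walk in Step~2 of \Update{}, and let $K=\cl(\var(\sigma_f(x)))$. Except with probability $6s^22^{-q}$, the following hold.
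\begin{itemize}
\item[(i)] Every owner near $x$ is inside $K$.
\item[(ii)] Every true term not inside $K$ has more than $2q$ literals outside $K$ that $x$ violates.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:loose} to each owner, and to the term $M|_{[n]\setminus\cl(\var(T))}$ for each pair of true terms $M,T$. These are at most $2s+s^2\le2s^2$ terms, all fixed before the walk. So we may assume that $x$ is loose for none of them. Let $B$ be the union of the sets $\viol(x,M)$ over the owners $M$ near $x$. Call a true term \emph{active} if $x$ satisfies it.

We first claim that
\begin{equation}\label{eq:safe}
x^{\oplus Q}\in\Omega\quad\text{whenever $T$ is active, $|Q|\le q$, and $Q\cap(B\cup\var(T))=\emptyset$.}
\end{equation}
The point $x^{\oplus Q}$ satisfies $T$, so it is positive. Suppose that $h(x^{\oplus Q})=1$. Then for some $j$ and some true term $M$, the point $x^{\oplus Q}$ satisfies $\sigma_j$ and $M|_{V_j}$, and $w$ satisfies the rest of $M$. By (W1) the rest has at most $q$ literals. So both $\sigma_j$ and $M$ are near $x$, and $Q$ contains no variable on which $x$ violates either of them. It follows that $x$ itself satisfies $\sigma_j$ and $M|_{V_j}$. Then $h(x)=1$, contrary to $x\in\Omega$. This proves \eqref{eq:safe}.

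Since $x$ is not loose for any owner, \eqref{eq:safe} implies
\begin{equation}\label{eq:few}
|\var(M)\setminus(B\cup\var(T))|<6q\quad\text{for every active $T$ and every owner $M$ near $x$.}
\end{equation}

To prove (i), let $\calM$ be the family of owners that are near $x$ and not inside $K$. Choose an active term $T$, inside $K$ if possible. We count the variables $v\notin K$ that occur in $\calM$, in three groups.
\begin{itemize}
\item If $v\in B$, then $v\in\viol(x,M)$ for some $M\in\calM$. There are at most $2q|\calM|$ such variables.
\item If $v\notin B\cup\var(T)$, then \eqref{eq:few} applies. There are at most $6q|\calM|$ such variables.
\item Suppose that $v\in\var(T)\setminus B$. Then $T$ is not inside $K$, so by the choice of $T$ all active terms belong to $\calM$. Since $v$ is not a variable of $\sigma_f(x)$, the point $x^{\oplus v}$ satisfies some true term $M$. This term is near $x$ and $v\notin B$, so $x$ satisfies $M$ too. Thus $M$ is active and $v\notin\var(M)$. By \eqref{eq:few} with the roles of $M$ and $T$ exchanged, each active $M$ accounts for fewer than $6q$ such variables. There are at most $6q|\calM|$ in all.
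\end{itemize}
The total is at most $14q|\calM|=c|\calM|$. By Lemma~\ref{lem:closure}(ii), $\calM$ is empty.

To prove (ii), fix an active term $T$. By (i), $B\cup\var(T)\subseteq K$. Since $\sigma_f(x)\subseteq T$, it follows that $K=\cl(\var(T))$. If a true term $M$ is not inside $K$, then $M'=M|_{[n]\setminus K}$ has more than $14q$ literals. If $x$ violated at most $2q$ of them, it would satisfy at least $6q$, and \eqref{eq:safe} would make $x$ an $M'$-loose point. We assumed that it is not.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:update}]
Assume that $w$ is good. In Step~1, the inputs to \Grow{} have the required signs, and the positive input agrees with $w$ outside $K_j$. So (W2) gives the hypothesis of Lemma~\ref{lem:grow}. In Step~2(a), the point $(x_{V_j},w)$ is negative because $\sigma_j(x)=1$ and $h(x)=0$. The positive input agrees with $x^j$ outside $K_j$, so (I2) gives the hypothesis. In both cases $H_j$ grows and (I1) is preserved.

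In Step~2(b), (I1) is trivial for the new anchor, and (I2) is Lemma~\ref{lem:anchor}(ii). If $x$ and an earlier anchor $x^j$ satisfied the same true term $T$, then $x$ would satisfy $\sigma_j\subseteq T$ and $(x_{V_j},x^j)$ would satisfy $T$. Step~2(a) would then have applied, so (I3) is preserved.

The failure probability is at most $(2s^2+5s+6s^2)2^{-q}\le11s^22^{-q}$. Each step of a walk uses at most $s+1$ membership queries, so the running time is $\poly(n,s)$.
\end{proof}

\section{Conditional Optimality: Proof of Theorem~\ref{thm:hard}}

We follow Angluin and Kharitonov \cite{AK95}, and add a padding step that equalizes the sizes of the terms. The assumption of the theorem means the following. There is a signature scheme for $N$-bit messages, with polynomial-time key generation and deterministic polynomial-time signing and verification, in which honest signatures always verify. For large $N$, no circuit of size $N^{O(\log N)}$ that has the public key and a signing oracle can sign a new message with probability $1/100$. Standard constructions give such schemes from subexponentially secure one-way functions \cite{Rom90}.

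Let $g$ be a junta on $\kappa=\lfloor\log N\rfloor\ge3$ of $N$ variables. It is an OR of at most $N$ terms of size exactly $\kappa$. Generate a pair of keys, and write the verifier as a circuit with $N^{O(1)}$ gates of fan-in two. Introduce variables for a message $x$, a signature, and the value of every gate. Let $\mathrm{Bad}$ be the function which says that some gate value is inconsistent with its inputs, or that the output gate is $0$. It is a DNF with $N^{O(1)}$ terms of size at most $3$. Splitting on further variables replaces each of these terms by at most $N$ terms of size exactly $\kappa$. Hence
\[
F=g(x)\vee\mathrm{Bad}
\]
is an exact DNF with $N^{O(1)}$ terms and variables.

Let $\mathrm{enc}(x)$ consist of $x$, its signature, and the correct gate values. Then $F(\mathrm{enc}(x))=g(x)$. Draw $t(N^{O(1)})$ labeled examples of $g$, encode them, and run the assumed learner for $F$ on them. Answer a membership query with $1$ if it satisfies $\mathrm{Bad}$. Otherwise, if its message $x$ is among the examples, answer with the known value $g(x)$. Otherwise abort.

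A query that causes an abort contains a valid signature on a new message. If aborts had probability $1/100$, then hard-wiring a suitable choice of labeled examples and of the learner's coins would give a forger of size $N^{O(\log N)}$. Until an abort the simulation is perfect. So with probability at least $0.98$ it returns a hypothesis $h$ such that $h\circ\mathrm{enc}$ has error at most $1/10$ for $g$. \qed

\begin{remark}\label{rem:barriers}
The same proof has three further consequences, each provided that the signatures are secure against circuits of size polynomial in $N$ and the learner's running time.

First, if $g$ is any DNF with $N$ terms of size at most $\kappa+\Delta$, then splitting the short terms gives an $F$ of spread at most $\Delta$. So learning DNFs of spread $\Delta$ with queries is as hard as learning DNFs of width $\Delta+\log N$ without them. The best bounds we know for the latter problem come from Fact~\ref{fact:ks}, and they also have $\sqrt\Delta$ in the exponent.

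Second, $g$ may be any DNF at all. This is the original reduction of \cite{AK95}, and it turns a quasi-polynomial learner with queries into one without them.

Third, without splitting, the reduction adds only a constant number of terms per gate. So if the verifier can have $N^{1+o(1)}$ gates, then lowering the exponent $1/3$ in Theorem~\ref{thm:general} would improve on \cite{KS04} for $N$-term DNFs over $N$ variables.
\end{remark}

\end{document}
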